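\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfk}{\mathbf k}
\newcommand{\bfo}{\mathbf 0}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp Estimates for the Laplace Transform]
{Sharp $L^p$ Estimates for the Laplace Transform on Symmetric Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

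\begin{abstract}
Let $V$ be a simple Euclidean Jordan algebra of dimension $n$ and rank
$r$, with symmetric cone $\Omega$. Each point $\nu$ of the Wallach set
gives a unitary highest weight representation on a space
$L^2(\overline\Omega,d\mu_\nu)$, with the Laguerre function $e^{-\tr x}$
as highest weight vector. For $0<\nu<n/r$ the boundary value of the
Laplace transform maps this space into $L^p(V)$, where $p=2n/(r\nu)$.
We compute the norm of this map and prove that, up to scalars, the
extremal functions form the orbit of the highest weight vector. The
result holds for all such $\nu$ on the cones of real symmetric and
complex Hermitian matrices, and on every symmetric cone when
$p\ge 10/3$. In particular, we obtain the sharp Strichartz inequality
for the half-wave equation in $\R^{1+4}$. This is the first case of the
conjecture on extremals for the light cone in which the exponent is not
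an even integer. The proof evaluates a second variation by means of the
coefficients in the recursion relations for the Laguerre functions.
\end{abstract}
\maketitle

\section*{Introduction}
\noindent Many sharp inequalities of analysis compare two norms that are
invariant under the same Lie group. When one of them is the norm of a
highest weight representation, one expects the highest weight vector to
be extremal. This article studies that expectation for the Laplace
transform on a symmetric cone $\Omega$ in a simple Euclidean Jordan
algebra $V$ of dimension $n$ and rank $r$.

The scalar unitary highest weight representations attached to the tube
$T(\Omega)=\Omega+iV$ were determined by M. Vergne and H. Rossi
\cite{rv} and by N. Wallach \cite{w}. They are indexed by the points
$\nu$ of the Wallach set and act on spaces
$L^2(\overline\Omega,d\mu_\nu)$. At the discrete points of that set,
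$\mu_\nu$ lives on the elements of a fixed rank in the boundary of the
cone. The Laplace transform carries these spaces to spaces of
holomorphic functions on $T(\Omega)$, whose norms were computed by
J. Faraut and A. Kor\'anyi \cite{fk90,fk}. M. Davidson, G. \'Olafsson and
G. Zhang \cite{doz}, and then M. Aristidou, Davidson and \'Olafsson
\cite{ado}, used this correspondence to derive recursion relations for
the Laguerre functions $\ell^\nu_\bfm$. The first of these functions,
$\ell_\bfo^\nu(x)=e^{-\tr x}$, is the highest weight vector.

These are results about Hilbert spaces. For $0<\nu<n/r$ the same
representation also preserves the $L^p(V)$ norm of the boundary value
\[
\cE_\nu f(y)=\int e^{-i(y,x)}f(x)\,d\mu_\nu(x),\qquad p=\frac{2n}{r\nu}.
\]
We ask whether $\ell_\bfo^\nu$ maximizes the ratio
$\norm{\cE_\nu f}_{L^p}/\norm{f}_{L^2}$.

For the invariant measure on the forward light cone in $\R^n$, the
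boundedness of $\cE_\nu$ is the inequality proved by R. Strichartz in
1977 \cite{str}, and $p=2n/(n-2)$. In 2007 D. Foschi \cite{fo} found the
extremals for $n=3$ and $n=4$, where $p=6$ and $p=4$. The same
exponential functions are conjectured to be extremal for every $n$; see
the survey \cite{not}. F. Gon\c calves and G. Negro \cite{gn} proved that
they are local maximizers. As far as we know, the conjecture has not been
proved in any dimension where $p$ is not an even integer. Even exponents
are special on every cone, because one can then expand the $L^p$ norm and
apply the Cauchy--Schwarz inequality, as in \cite{bu,fo}. In rank one the
question was answered for all $\nu$ by O. F. Brevig, A. Kulikov, K. Seip
and I. Zlotnikov \cite{bksz}. Their work follows Kulikov's solution
\cite{ku} of the analogous problem for Bergman norms on the disc, which
was recently extended to the ball by D. Kalaj \cite{ka}.

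We give an affirmative answer in arbitrary rank, with no arithmetic
condition on $p$. The answer is complete for real symmetric and complex
Hermitian matrices, where it includes sharp Fourier restriction
inequalities for the positive semidefinite matrices of each rank. On the
other cones it covers all $p\ge 10/3$, and so includes the light cone in
$\R^5$. We do not settle the light cones of dimension $n\ge6$.
Remark \ref{rem-open} describes the cases left open.

Our strategy comes from the work of R. Frank and E. Lieb on the
Hardy--Littlewood--Sobolev inequality \cite{fl}. They move the center of
mass of an extremal to the origin, an idea of J. Hersch \cite{he}, and
test the second variation with coordinate functions. We approach the
critical exponent from below, as F. Hang and P. Yang do in \cite{hy}.
Three further steps are needed here. First, the kernel is oscillatory,
and we use a family of complex test functions $\zeta+s\bar\zeta$. Second,
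the resulting sums involve the coefficients $c_\bfm(j)$ of the creation
relation in \cite[Theorem 5.2]{ado}, and we evaluate them in closed form.
Third, for the light cone in $\R^5$ and for one orbit of the exceptional
cone, the second variation only confines an extremal to an explicit
neighborhood of the highest weight vector. There we finish the proof with
the Hardy--Stein identity.

The plan of the article is the following. Sections \ref{s1} and \ref{s2}
collect what we need about Jordan algebras and the bounded realization of
$T(\Omega)$. Section \ref{s3} introduces the highest weight
representations and transfers the problem to the Shilov boundary. The
sums of recursion coefficients are computed in Section \ref{s4}. In
Section \ref{s5} we prove the main result. In its statement $d$ is the
Peirce constant of $V$, $\Gamma_\Omega$ is the gamma function of the
cone, and $\mu_\nu$ is normalized to have Laplace transform
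$\det(z)^{-\nu}$.
\medskip

\noindent\textbf{Theorem \ref{th-main}.} \textit{Let $\nu$ be in the
Wallach set, $0<\nu<n/r$, and $p=2n/(r\nu)$. Assume that at least one of
the following holds:
\[
\mathrm{(a)}\ d\le2,\qquad
\mathrm{(b)}\ \Big(\frac nr-\nu\Big)^2>\Big(\frac d2-1\Big)\frac nr,\qquad
\mathrm{(c)}\ p\ge\frac{10}3 .
\]
Then, for all $f\in L^2(\overline\Omega,d\mu_\nu)$,
\[
\int_V|\cE_\nu f(y)|^p\,dy\le
\frac{(2\pi)^n}{\Gamma_\Omega(n/r)}\Big(\int|f|^2\,d\mu_\nu\Big)^{p/2}.
\]
Equality holds if and only if $f(x)=c\,e^{-(w,x)}$ with $c\in\C$ and
$w\in T(\Omega)$.}
\medskip

\noindent Write $|D|$ for the Fourier multiplier with symbol $|\xi|$.
The light cone in $\R^5$ gives:
\medskip

\noindent\textbf{Theorem \ref{th-wave}.} \textit{For all
$\phi\in\dot H^{1/2}(\R^4)$,
\[
\norm{e^{it|D|}\phi}_{L^{10/3}(\R^{1+4})}\le
(54\pi)^{-1/10}\,\norm{\,|D|^{1/2}\phi}_{L^2(\R^4)}.
\]
Equality holds if and only if
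$\widehat\phi(\xi)=c\,|\xi|^{-1}e^{-a|\xi|+b\cdot\xi}$ with $a,c\in\C$,
$b\in\C^4$ and $\re a>|\re b|$.}

\section{Jordan Algebras and the Wallach Set}\label{s1}
\noindent We begin with notation and some standard facts, all of which
are proved in \cite{fk}.

Let $V$ be a simple Euclidean Jordan algebra with identity $e$, dimension
$n$, rank $r$ and Peirce constant $d$. If $r=1$, then $V=\R$ and we put
$d=1$. If $r=2$, then $\Omega$ is a Lorentz cone and $d=n-2\ge1$. If
$r\ge3$, then $V$ consists of the Hermitian matrices over the real
numbers, the complex numbers or the quaternions, with $d=1,2,4$, or else
$r=3$ and $d=8$. We set
\[
\theta=\frac d2,\qquad N=\frac nr=1+(r-1)\theta .
\]
The Jordan determinant is denoted by $\Delta$. The inner product
$(x,y)=\tr(xy)$ fixes the Lebesgue measure on $V$ and is extended
bilinearly to $V_\C$. The gamma function of the cone is
\[
\Gamma_\Omega(\nu)=(2\pi)^{(n-r)/2}\prod_{j=1}^r\Gamma(\nu-(j-1)\theta),
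\]
and the \textit{Wallach set} is
$\{0,\theta,\dots,(r-1)\theta\}\cup((r-1)\theta,\infty)$.

\begin{prop}[Gindikin; see {\cite[Chapter VII]{fk}}]
For $\nu$ in the Wallach set there is a positive tempered measure
$\mu_\nu$ on $\overline\Omega$ such that
\[
\int e^{-(z,x)}\,d\mu_\nu(x)=\Delta(z)^{-\nu},\qquad z\in T(\Omega).
\]
If $\nu>(r-1)\theta$, then
$d\mu_\nu=\Gamma_\Omega(\nu)^{-1}\Delta(x)^{\nu-N}dx$ on $\Omega$. If
$\nu=k\theta$ with $k\le r-1$, then $\mu_\nu$ is carried by the elements
of rank $k$.
\end{prop}

The case $\nu=N$ and the Plancherel theorem give
\begin{equation}\label{eq-int}
\int_V|\Delta(e+iy)|^{-2N}\,dy=\frac{\pi^n}{\Gamma_\Omega(N)}.
\end{equation}
From now on $\nu$ is a point of the Wallach set with $0<\nu<N$, and
\[
p=\frac{2N}{\nu}>2,\qquad \delta=N-\nu,\qquad
s_0=1-\frac2p=\frac\delta N .
\]

\section{The Bounded Domain $\cD$}\label{s2}
\noindent The facts recalled in this section can be found in
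\cite[Chapters X--XIII]{fk} and \cite{fk90}. The Cayley transform
$\mathbf c(z)=(z-e)(z+e)^{-1}$ maps $T(\Omega)$ onto the open unit ball
$\cD$ of the spectral norm $|\cdot|_\infty$ on $V_\C$. The Shilov
boundary of $\cD$ is $S=\{z\mid \bar z=z^{-1}\}$. Let $K$ be the identity
component of the group of linear automorphisms of $\cD$. It contains the
scalars of modulus one, acts transitively on $S$, and preserves
$(z|w)=(z,\bar w)$. In particular $(z|z)=r$ on $S$.

Let $\sigma$ be the $K$-invariant probability measure on $S$. We write
$\norm{\cdot}_q$ for the norm of $L^q(S,\sigma)$. With the constant fixed
by \eqref{eq-int},
\begin{equation}\label{eq-cayley}
\int_S\phi\,d\sigma=\frac{\Gamma_\Omega(N)}{\pi^n}
\int_V\phi(\mathbf c(iy))\,|\Delta(e+iy)|^{-2N}\,dy .
\end{equation}

\subsection{Automorphisms and the Center of Mass}
Let $h(z,w)$ be the $K$-invariant polynomial in $z$ and $\bar w$ with
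$h(z,e)=\Delta(e-z)$. Its expansion begins with $1-(z|w)$, and
\begin{equation}\label{eq-hc}
h(\mathbf c(z),\mathbf c(w))=
\frac{2^r\Delta(z+\bar w)}{\Delta(z+e)\Delta(\bar w+e)} .
\end{equation}
It has no zeros on $\overline\cD\times\cD$, and
$0<h(w,w)\le1-|w|_\infty^2$ on $\cD$. The polynomial
$t\mapsto h(tz,w)=h(z,\bar tw)$ has degree at most $r$. Factoring it, we
find for $z\in\overline\cD$ and $w\in\cD$ that
\begin{equation}\label{eq-factor}
\log h(z,w)=\sum_{j=1}^r\log(1-t_j),\qquad\text{where }|t_j|\le|w|_\infty .
\end{equation}

For $w\in\cD$ let $g_w$ be the geodesic symmetry of $\cD$ that
interchanges $0$ and $w$. It is an involution, extends holomorphically to
a neighborhood of $\overline\cD$, preserves $S$, and satisfies
\begin{equation}\label{eq-hg}
h(g_wz,g_wv)=\frac{h(w,w)\,h(z,v)}{h(z,w)\,h(w,v)} .
\end{equation}
The image of $\sigma$ under $g_w$ is $P(w,\cdot)\,\sigma$, where
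\[
P(w,z)=h(w,w)^N|h(z,w)|^{-2N}
\]
is the Poisson kernel. From \eqref{eq-hg} and the expansion of $h$ we
get, uniformly for $z\in S$,
\begin{equation}\label{eq-P}
\begin{split}
P(g_wv,z)&=P(v,g_wz)P(w,z),\\
\log P(v,z)&=2N\re(z|v)+O(|v|_\infty^2)\qquad(v\to0).
\end{split}
\end{equation}

\begin{lem}\label{le-center}
Let $\rho$ be a probability measure on $S$ that is absolutely continuous
with respect to $\sigma$. Then $\int_S g_wz\,d\rho(z)=0$ for some
$w\in\cD$.
\end{lem}

\begin{proof}
Put $\Phi(w)=\int\log P(w,z)\,d\rho(z)$ and $M(w)=-\log h(w,w)$. Then
$M(w)\to\infty$ as $w\to\partial\cD$, and \eqref{eq-factor} gives
\[
-r(M(w)+\log2)\le\log|h(z,w)|\le r\log2 .
\]
The function $\log|h(\cdot,w)|$ has mean zero on each circle
$\{e^{it}z\}$, so its $L^1(\sigma)$ norm is at most $2r\log2$. Hence, as
$w\to\partial\cD$, the functions $M(w)^{-1}\log|h(\cdot,w)|$ stay bounded
and tend to zero in measure. It follows that $\Phi(w)/M(w)\to-N$, so
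$\Phi$ attains its maximum at some $w\in\cD$. By \eqref{eq-P},
\[
0\ge\Phi(g_wv)-\Phi(w)=2N\re\int_S(g_wz|v)\,d\rho(z)+O(|v|_\infty^2)
\]
for all small $v$. The linear term must vanish.
\end{proof}

\subsection{Spherical Polynomials}
A \textit{signature} is an $r$-tuple of integers
$\bfm=(m_1,\dots,m_r)$ with $m_1\ge\dots\ge m_r$. We write $\bfm\ge0$ if
$m_r\ge0$, and $|\bfm|=m_1+\dots+m_r$. There is an orthogonal
decomposition
\[
L^2(S)=\bigoplus_\bfm\cP_\bfm
\]
into mutually inequivalent irreducible $K$-modules. If $\bfm\ge0$, then
$\cP_\bfm$ consists of holomorphic polynomials, homogeneous of degree
$|\bfm|$. Let $E_\bfm(z,w)$ be the kernel of the orthogonal projection
$E_\bfm$ onto $\cP_\bfm$, and write $u_\bfm=E_\bfm u$ for $u\in L^1(S)$.

The spherical function $\psi_\bfm$ is given by
$E_\bfm(z,e)=d_\bfm\psi_\bfm(z)$, where $d_\bfm=\dim\cP_\bfm$. It
satisfies $\norm{\psi_\bfm}_2^2=1/d_\bfm$ and, on $S$,
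\begin{equation}\label{eq-sym}
\Delta\,\psi_\bfm=\psi_{(m_1+1,\dots,m_r+1)},\qquad
\overline{\psi_\bfm}=\psi_{(-m_r,\dots,-m_1)} .
\end{equation}
For $\lambda\in\C$ and $\bfm\ge0$ put
$(\lambda)_\bfm=\prod_{j=1}^r\prod_{i=0}^{m_j-1}(\lambda-(j-1)\theta+i)$.
The Faraut--Kor\'anyi formula \cite{fk90} states that
\begin{equation}\label{eq-FK}
h(z,w)^{-\lambda}=\sum_{\bfm\ge0}\frac{(\lambda)_\bfm}{(N)_\bfm}E_\bfm(z,w),
\end{equation}
uniformly on compact subsets of $\cD\times\overline\cD$.

\section{Highest Weight Representations}\label{s3}
\noindent In this section we replace $\cE_\nu$ by the inclusion of a
Hilbert space of holomorphic functions into $L^p(S)$.

\subsection{The Space $\cH_\nu$}
Let $\Lambda_\nu$ be the set of $\bfm\ge0$ with $(\nu)_\bfm\ne0$. If
$\nu>(r-1)\theta$, this is the set of all $\bfm\ge0$. If $\nu=k\theta$
with $k\le r-1$, it is the set of $\bfm\ge0$ with $m_{k+1}=0$. Put
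\[
\omega_\bfm=\frac{(\nu)_\bfm}{(N)_\bfm}\quad(\bfm\in\Lambda_\nu),
\qquad \omega_\bfm=0\quad(\bfm\notin\Lambda_\nu).
\]
For $\bfm\in\Lambda_\nu$, each of the $|\bfm|$ factors of $\omega_\bfm$
lies in $(0,1)$. By \eqref{eq-FK}, the Hilbert space $\cH_\nu$ with
reproducing kernel $h(z,w)^{-\nu}$ consists of the holomorphic functions
$F=\sum_{\bfm\in\Lambda_\nu}F_\bfm$, $F_\bfm\in\cP_\bfm$, for which
\[
\norm F^2=\sum_{\bfm\in\Lambda_\nu}\omega_\bfm^{-1}\norm{F_\bfm}_2^2<\infty .
\]
Norms and inner products without a subscript always refer to $\cH_\nu$.
The series for $F$ converges in $L^2(S)$, and we identify $F$ with this
boundary value.

The following non-sharp estimate is proved by analytic interpolation, as
in \cite{str}.

\begin{prop}\label{pr-bdd}
The inclusion $\cH_\nu\subset L^q(S)$ is bounded for $q=p$ and compact
for $2\le q<p$.
\end{prop}

\begin{proof}
For $0<t<1$ let $A_{\lambda,t}$ be the integral operator on $S$ with
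kernel $h(tz,w)^{-\lambda}$. By \eqref{eq-factor},
$|\im\log h|\le r\pi/2$. So for real $\tau$ the norm of
$A_{i\tau,t}:L^1\to L^\infty$ is at most $e^{r\pi|\tau|/2}$. Since
$N-(j-1)\theta\ge1$ for all $j$, we also have
\[
\Big|\frac{(N+i\tau)_\bfm}{(N)_\bfm}\Big|^2\le
\prod_{l=1}^\infty\Big(1+\frac{\tau^2}{l^2}\Big)^r\le e^{r\pi|\tau|}.
\]
By \eqref{eq-FK}, the norm of $A_{N+i\tau,t}$ on $L^2$ is therefore at
most $e^{r\pi|\tau|/2}$. Stein's interpolation theorem \cite{st} shows
that $A_{\nu,t}:L^{p'}\to L^p$ has norm at most a constant $A$
independent of $t$. Letting $t\to1$, we get
$\sum\omega_\bfm\norm{u_\bfm}_2^2\le A\norm u_{p'}^2$ for $u\in L^2(S)$.
Hence $|\int F\bar u\,d\sigma|^2\le A\norm F^2\norm u_{p'}^2$, which is
the first assertion.

Next, $\omega_\bfm\le\prod_{i=0}^{m_1-1}\frac{\nu+i}{N+i}$ tends to zero
as $|\bfm|\to\infty$ in $\Lambda_\nu$. So the inclusion into $L^2(S)$ is
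compact, and H\"older's inequality gives the second assertion.
\end{proof}

For $2<q\le p$ let $C_q$ be the norm of the inclusion
$\cH_\nu\subset L^q(S)$. The constant function shows that $C_q\ge1$.
Since $\sigma$ is a probability measure, $C_q$ increases to $C_p$ as $q$
increases to $p$. For $u\in L^{p'}(S)$ define $\cT u\in\cH_\nu$ by
\[
\langle H,\cT u\rangle=\int_S H\bar u\,d\sigma,\qquad H\in\cH_\nu .
\]
Then
\begin{equation}\label{eq-T}
(\cT u)_\bfm=\omega_\bfm u_\bfm,\qquad
\norm{\cT u}^2=\sum_\bfm\omega_\bfm\norm{u_\bfm}_2^2 .
\end{equation}

The part of the group action that we need is given by
\[
U_wF=J_w\cdot(F\circ g_w),\qquad J_w(z)=h(w,w)^{\nu/2}h(z,w)^{-\nu},
\qquad w\in\cD .
\]
By \eqref{eq-hg}, $J_w\cdot(J_w\circ g_w)=1$ and $U_w$ is a unitary
involution of $\cH_\nu$. As $|J_w|^p=P(w,\cdot)$ on $S$, a change of
variables gives
\begin{equation}\label{eq-cov}
\int_S\phi\,|U_wF|^q\,d\sigma=
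\int_S(\phi\circ g_w)\,|F|^q\,P(w,\cdot)^{1-q/p}\,d\sigma
\end{equation}
for bounded $\phi$ and $2<q\le p$. In particular
$\norm{U_wF}_p=\norm F_p$.

\subsection{The Laplace Transform}
For $f\in L^2(\overline\Omega,d\mu_\nu)$ put
\[
\cL_\nu f(z)=\int e^{-(z,x)}f(x)\,d\mu_\nu(x),\qquad z\in T(\Omega).
\]
Its boundary value $\cE_\nu f$ is defined as the Fourier transform of the
tempered distribution $f\mu_\nu$.

\begin{prop}\label{pr-laplace}
The formula
\[
F(\mathbf c(z))=2^{-r\nu/2}\Delta(z+e)^\nu\cL_\nu f(z)
\]
defines a unitary map $f\mapsto F$ of $L^2(\overline\Omega,d\mu_\nu)$
onto $\cH_\nu$. The multiples of the functions $e^{-(w,x)}$,
$w\in T(\Omega)$, correspond to the multiples of the functions $J_v$,
$v\in\cD$. Moreover,
\begin{equation}\label{eq-transfer}
\int_V|\cE_\nu f|^p\,dy=\frac{(2\pi)^n}{\Gamma_\Omega(N)}\norm F_p^p .
\end{equation}
\end{prop}

\begin{proof}
Let $f_w(x)=e^{-(\bar w,x)}$. The inner product of $f$ with $f_w$ is
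$\cL_\nu f(w)$, and $\cL_\nu$ is injective. So the $f_w$ span a dense
subspace, and $\cL_\nu$ is unitary onto the space with reproducing kernel
$\cL_\nu f_w(z)=\Delta(z+\bar w)^{-\nu}$. The first two assertions now
follow from \eqref{eq-hc}.

On the span of the $f_w$, formula \eqref{eq-transfer} follows from
\eqref{eq-cayley} and $p\nu=2N$. It extends to all $f$ by Proposition
\ref{pr-bdd}, because $\cE_\nu$ is continuous into the space of tempered
distributions.
\end{proof}

\begin{rem}
For $\nu>(r-1)\theta$ this map sends the Laguerre function
$\ell^\nu_\bfm$ to $2^{-r\nu/2}(\nu)_\bfm\psi_\bfm$; see
\cite[Chapter XV]{fk}. For every $\nu$, the highest weight vector
$e^{-\tr x}$ goes to a constant.
\end{rem}

\section{The Recursion Coefficients}\label{s4}
\noindent Given a signature $\bfm$, put $x_j=m_j-(j-1)\theta$ and
\[
c_\bfm(j)=\prod_{i\ne j}\frac{x_j-x_i+\theta}{x_j-x_i},\qquad
\tilde c_\bfm(j)=\prod_{i\ne j}\frac{x_j-x_i-\theta}{x_j-x_i}.
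\]
The $c_\bfm(j)$ are the coefficients in the creation relation for
$\ell_\bfm^\nu$ in \cite[Theorem 5.2]{ado}. Both families are
nonnegative, since $|x_j-x_i|\ge\theta$.

Let $\gamma_j$ be the $j$th unit vector. Then $c_\bfm(j)=0$ if
$\bfm+\gamma_j$ is not a signature, and $\tilde c_\bfm(j)=0$ if
$\bfm-\gamma_j$ is not a signature. Such terms are omitted from the sums
below. On $S$ we have
\begin{equation}\label{eq-pieri}
(\tr z)\,\psi_\bfm=\sum_{j=1}^rc_\bfm(j)\psi_{\bfm+\gamma_j},\qquad
(\overline{\tr z})\,\psi_\bfm=\sum_{j=1}^r\tilde c_\bfm(j)\psi_{\bfm-\gamma_j}.
\end{equation}
For $\bfm\ge0$ the first identity is the Pieri formula for spherical
polynomials; see \cite{zh}. The remaining cases follow from
\eqref{eq-sym}.

For $\bfm\in\Lambda_\nu$ define
\[
a_\bfm=\frac1r\sum_{j=1}^rc_\bfm(j)\frac{\omega_{\bfm+\gamma_j}}{\omega_\bfm},
\qquad
b_\bfm=\frac1r\sum_{j=1}^r\tilde c_\bfm(j)\frac{\omega_{\bfm-\gamma_j}}{\omega_\bfm}.
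\]
In particular $a_\bfo=\nu/N=2/p$ and $b_\bfo=0$. Let
$\zeta_1,\dots,\zeta_n$ be the coordinates of $z/\sqrt r$ in an
orthonormal basis of $V_\C$, so that $\sum_i|\zeta_i|^2=1$ on $S$.

\begin{prop}\label{pr-sums}
Let $u\in L^{p'}(S)$ and $F=\cT u$. Then
\[
\sum_{i=1}^n\norm{\cT(\zeta_iu)}^2\ge\sum_{\bfm\in\Lambda_\nu}a_\bfm\norm{F_\bfm}^2,
\qquad
\sum_{i=1}^n\norm{\cT(\bar\zeta_iu)}^2\ge\sum_{\bfm\in\Lambda_\nu}b_\bfm\norm{F_\bfm}^2 .
\]
\end{prop}

\begin{proof}
Fix a signature $\bfk$. The operator
$Q_\bfk=\sum_i\bar\zeta_iE_\bfk\zeta_i$ has finite rank and the
continuous $K$-invariant kernel $r^{-1}(w|z)E_\bfk(z,w)$. It therefore
acts on each $\cP_\bfm$ by a scalar. Computing the trace of
$E_\bfm Q_\bfk$, we find that this scalar is
\begin{multline*}
\frac1{rd_\bfm}\int_S\int_S(w|z)E_\bfk(z,w)E_\bfm(w,z)\,d\sigma(w)\,d\sigma(z)\\
=\frac{d_\bfk}{r}\int_S(\tr w)\,\psi_\bfm(w)\overline{\psi_\bfk(w)}\,d\sigma(w).
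\end{multline*}
By \eqref{eq-pieri} it equals $c_\bfm(j)/r$ if $\bfk=\bfm+\gamma_j$, and
zero otherwise. Thus $Q_\bfk$ is a finite combination of the projections
$E_\bfm$, also as an operator on $L^1(S)$. Now
$\sum_i\norm{(\zeta_iu)_\bfk}_2^2=\int(Q_\bfk u)\bar u\,d\sigma$.
Multiplying by $\omega_\bfk$, summing over $\bfk$ and using \eqref{eq-T},
we obtain
\[
\sum_i\norm{\cT(\zeta_iu)}^2=
\sum_\bfm\Big(\frac1r\sum_jc_\bfm(j)\,\omega_{\bfm+\gamma_j}\Big)\norm{u_\bfm}_2^2 .
\]
All terms are nonnegative. Keep those with $\bfm\in\Lambda_\nu$ and use
$\norm{F_\bfm}^2=\omega_\bfm\norm{u_\bfm}_2^2$. This proves the first
inequality. The second follows in the same way from the second identity
in \eqref{eq-pieri}.
\end{proof}

\begin{lem}\label{le-ab}
For $\bfm\in\Lambda_\nu$,
\begin{equation}\label{eq-a}
a_\bfm=\frac2p+\frac{\delta}{r\theta}(\Pi_\bfm-\Pi_\bfo),\qquad
\text{where }\ \Pi_\bfm=\prod_{j=1}^r\Big(1-\frac{\theta}{N+x_j}\Big).
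\end{equation}
If $\bfm\ne\bfo$, then $b_\bfm\ge r^{-1}(1+\theta)^{1-r}$.
\end{lem}

\begin{proof}
Whenever $\bfm+\gamma_j$ is a signature,
\[
\frac{\omega_{\bfm+\gamma_j}}{\omega_\bfm}=\frac{\nu+x_j}{N+x_j}
=1-\frac{\delta}{N+x_j}.
\]
This includes the case $\bfm+\gamma_j\notin\Lambda_\nu$, in which
$\nu+x_j=0$. Consider the partial fraction expansion
\[
\prod_{j=1}^r\Big(1+\frac\theta{y-x_j}\Big)=1+\theta\sum_{j=1}^r\frac{c_\bfm(j)}{y-x_j}.
\]
Its behavior at infinity gives $\sum_jc_\bfm(j)=r$. Its value at $y=-N$
then gives $a_\bfm=1-\frac{\delta}{r\theta}(1-\Pi_\bfm)$. Since
$a_\bfo=2/p$, this proves \eqref{eq-a}.

If $\bfm\ne\bfo$, let $j$ be the largest index with $m_j=m_1$. Then
$\bfm-\gamma_j\in\Lambda_\nu$ and $\omega_{\bfm-\gamma_j}\ge\omega_\bfm$.
The factors of $\tilde c_\bfm(j)$ with $i<j$ are at least $1$. Those with
$i>j$ are at least $(1+\theta)^{-1}$, because $x_j-x_i\ge1+\theta$. The
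$j$th term of $b_\bfm$ alone gives the lower bound.
\end{proof}

\begin{lem}\label{le-singular}
Suppose that $\theta>1$ and $\nu=k\theta$ with $1\le k\le r-1$.
\begin{enumerate}
\item If $\delta\ge\theta-1$, then
$a_\bfm\ge\frac2p-\frac{\theta-1}{N}\,b_\bfm$ for all
$\bfm\in\Lambda_\nu$.
\item If $k=1$ and $\bfm=(l,0,\dots,0)$, then
\[
a_\bfm=\frac2p-\frac{(\theta-1)\,l}{rN(l+N)},\qquad
b_\bfm=\frac{l}{r(l+\theta-1)} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $j\le k$ and $t>0$ put $y_j=m_j+(k-j)\theta=x_j+\nu-\theta$ and
\[
B_j=\frac1k\prod_{i\le k,\ i\ne j}\frac{y_j-y_i-\theta}{y_j-y_i},\qquad
\chi(t)=\sum_{j=1}^kB_j\frac{y_j}{y_j+t}.
\]
The $y_j$ and the $B_j$ are nonnegative. Expanding in partial fractions,
we find that $\sum_jB_j=1$ and
\begin{equation}\label{eq-chi}
\prod_{j=1}^k\Big(1+\frac\theta{y_j+t}\Big)
=1+\nu\sum_{j=1}^k\frac{B_j}{y_j+t}=\frac{t+\nu-\nu\chi(t)}{t}.
\end{equation}
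In particular $\chi$ is nonincreasing and $0\le\chi\le1$.

Only the indices $j\le k$ contribute to $b_\bfm$. For these, the factors
of $\tilde c_\bfm(j)$ with $i>k$ telescope, and
\[
\tilde c_\bfm(j)=\frac{kB_j\,y_j}{y_j+(r-k)\theta}.
\]
If $\bfm-\gamma_j$ is a signature, then
\[
\frac{\omega_{\bfm-\gamma_j}}{\omega_\bfm}=\frac{N+x_j-1}{\nu+x_j-1}
=\frac{y_j+(r-k)\theta}{y_j+\theta-1}.
\]
Hence $b_\bfm=\frac kr\chi(\theta-1)$.

The factors of $\Pi_\bfm$ with $j>k$ also telescope, with product
$(1-\theta)/\delta$. For $j\le k$ we have $N+x_j=y_j+\delta+\theta$. So
\eqref{eq-chi} with $t=\delta$ gives
$\Pi_\bfm=(1-\theta)/(N-\nu\chi(\delta))$. Since
$\Pi_\bfo=(1-\theta)/N$, formula \eqref{eq-a} becomes
\[
\frac2p-a_\bfm=\frac kr\cdot\frac{\theta-1}N\cdot
\frac{\delta\,\chi(\delta)}{N-\nu\chi(\delta)} .
\]
Part (1) follows from $N-\nu\chi(\delta)\ge\delta$ and
$\chi(\delta)\le\chi(\theta-1)$. For part (2), substitute
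$\chi(t)=l/(l+t)$.
\end{proof}

For real $s$ and $\bfm\in\Lambda_\nu$ we set
\[
\varphi_s(\bfm)=a_\bfm+s^2b_\bfm-\frac2p .
\]
Note that $\varphi_s(\bfo)=0$.

\begin{prop}\label{pr-gap}
If $\delta^2>(\theta-1)N$, then
$\inf\{\varphi_{s_0}(\bfm)\mid\bfm\in\Lambda_\nu,\ \bfm\ne\bfo\}>0$.
\end{prop}

\begin{proof}
Suppose first that $\theta\le1$. As $N+x_j\ge1$, the factors of
$\Pi_\bfm$ are nonnegative, and each increases with $m_j$. Therefore
$\Pi_\bfm\ge\Pi_\bfo$ and $\varphi_{s_0}(\bfm)\ge s_0^2b_\bfm$.

Suppose next that $\theta>1$. Then $\theta\ge3/2$ and $N\ge5/2$, so the
hypothesis forces $\delta>1$. Thus $\nu<(r-1)\theta$, and $\nu=k\theta$
for an integer $k$. Also $\delta N>\delta^2>(\theta-1)N$, so Lemma
\ref{le-singular}(1) applies and gives
\[
\varphi_{s_0}(\bfm)\ge\frac{\delta^2-(\theta-1)N}{N^2}\,b_\bfm .
\]
In both cases the lower bound for $b_\bfm$ in Lemma \ref{le-ab} finishes
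the proof.
\end{proof}

\section{Sharp Estimates}\label{s5}
\noindent By Proposition \ref{pr-laplace}, we have to show that $C_p=1$
and that only the multiples of the $J_w$ are extremal.

\subsection{The Second Variation}

\begin{prop}\label{pr-second}
Let $2<q\le p$. Suppose that $F\in\cH_\nu$ satisfies $\norm F=1$,
$\norm F_q=C_q$ and $\int_Sz\,|F(z)|^q\,d\sigma(z)=0$. Then, for every
real $s$,
\begin{equation}\label{eq-test}
\sum_{\bfm\in\Lambda_\nu}(a_\bfm+s^2b_\bfm)\norm{F_\bfm}^2\le
\frac2q+\frac{q}{2(q-1)}\Big(s-1+\frac2q\Big)^2 .
\end{equation}
\end{prop}

\begin{proof}
Put $u=C_q^{-q}|F|^{q-2}F$, which lies in $L^{q'}(S)\subset L^{p'}(S)$.
Let $\rho$ be the probability measure $C_q^{-q}|F|^q\sigma$. For
$H\in\cH_\nu$ the function
\[
t\mapsto C_q^{-q}\norm{F+tH}_q^q-\norm{F+tH}^q
\]
is twice differentiable and has a maximum at $t=0$. Its first derivative,
for $H$ and for $iH$, gives $\int H\bar u\,d\sigma=\langle H,F\rangle$.
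That is, $\cT u=F$. Its second derivative gives
\begin{equation}\label{eq-hess}
\int_S\Big[(q-1)\Big(\re\frac HF\Big)^2+\Big(\im\frac HF\Big)^2\Big]d\rho
\le\norm H^2\qquad\text{if }\langle H,F\rangle=0 .
\end{equation}

Let $\phi$ be a bounded function with $\int\phi\,d\rho=0$, and take
$H=\cT(\phi u)$. Then
\[
\langle F,H\rangle=\int_S\bar\phi\,d\rho=0,\qquad
\norm H^2=\re\int_S\frac HF\,\bar\phi\,d\rho .
\]
The Cauchy--Schwarz inequality and \eqref{eq-hess} now yield
\begin{equation}\label{eq-dual}
\norm{\cT(\phi u)}^2\le
\int_S\Big[\frac{(\re\phi)^2}{q-1}+(\im\phi)^2\Big]d\rho .
\end{equation}

By hypothesis $\int\zeta_j\,d\rho=0$ for every $j$. So we may apply
\eqref{eq-dual} to $\phi=\zeta+s\bar\zeta$, first with $\zeta=\zeta_j$
and then with $\zeta=i\zeta_j$. When the two inequalities are added, the
cross terms on the left cancel, and we get
\[
2\norm{\cT(\zeta_ju)}^2+2s^2\norm{\cT(\bar\zeta_ju)}^2\le
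\Big[\frac{(1+s)^2}{q-1}+(1-s)^2\Big]\int_S|\zeta_j|^2\,d\rho .
\]
Sum over $j$ and apply Proposition \ref{pr-sums}. The expression in
brackets is twice the right side of \eqref{eq-test}.
\end{proof}

Call a sequence of unit vectors $F^i\in\cH_\nu$ \textit{balanced} if
$\norm{F^i}_p\to C_p$ and
\begin{equation}\label{eq-bal}
\limsup_{i\to\infty}\sum_{\bfm\ne\bfo}\varphi_s(\bfm)\norm{F^i_\bfm}^2\le
\frac{p}{2(p-1)}(s-s_0)^2\qquad\text{for all }s\in\R .
\end{equation}

\begin{lem}\label{le-bal}
Balanced sequences exist. If $\norm F=1$ and $\norm F_p=C_p$, then for
some $w\in\cD$ the constant sequence $U_wF$ is balanced.
\end{lem}

\begin{proof}
Let $2<q<p$. By compactness there is a unit vector $F$ with
$\norm F_q=C_q$. Since $U_w$ is unitary, \eqref{eq-cov} gives
\[
\int_S|F|^qP(w,\cdot)^{1-q/p}\,d\sigma\le\int_S|F|^q\,d\sigma,
\qquad w\in\cD .
\]
By \eqref{eq-P}, the terms of first order in $w$ show that
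$\int z|F|^q\,d\sigma=0$. So \eqref{eq-test} holds for $F$. Also
$C_q\le\norm F_p\le C_p$. Letting $q$ increase to $p$, we obtain a
balanced sequence.

For the second assertion, apply Lemma \ref{le-center} to
$\rho=C_p^{-p}|F|^p\sigma$. By \eqref{eq-cov}, $U_wF$ satisfies the
hypotheses of Proposition \ref{pr-second} with $q=p$.
\end{proof}

\subsection{Functions Near the Highest Weight Vector}

\begin{lem}\label{le-HS}
Suppose that $p\ge3$, and put $\beta=1/(p-2)$. Let $F\in\cH_\nu$ and
$v=F-F(0)$. Then
\[
\big(\norm F_p^p-|F(0)|^p\big)^\beta\le
\Big(\frac{p^2}4|F(0)|^{p-2}\norm v_2^2\Big)^\beta+\norm v_p^{p\beta}.
\]
\end{lem}

\begin{proof}
By Proposition \ref{pr-bdd} we may assume that $F$ is a polynomial. For a
polynomial $G$ in one variable and $q\ge2$, Green's formula gives the
Hardy--Stein identity
\[
\int_0^{2\pi}|G(e^{it})|^q\frac{dt}{2\pi}-|G(0)|^q=
\frac{q^2}{2\pi}\int_{|\lambda|<1}|G|^{q-2}|G'|^2\log\frac1{|\lambda|}\,dA(\lambda),
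\]
where $dA$ is area measure. Apply it to $F(\lambda z)$ and to
$v(\lambda z)$, and integrate over $z\in S$. These two functions have the
same derivative in $\lambda$. With the measure
\[
d\tau=\frac1{2\pi}\,|\partial_\lambda v(\lambda z)|^2
\log\frac1{|\lambda|}\,dA(\lambda)\,d\sigma(z)
\]
we therefore have
\begin{gather*}
\norm F_p^p-|F(0)|^p=p^2\int|F(0)+v(\lambda z)|^{p-2}\,d\tau,\\
\norm v_p^p=p^2\int|v(\lambda z)|^{p-2}\,d\tau,\qquad
\norm v_2^2=4\int d\tau .
\end{gather*}
The lemma is now the triangle inequality in $L^{p-2}(\tau)$.
\end{proof}

\begin{prop}\label{pr-conv}
Suppose that $\delta^2>(\theta-1)N$ or that $p\ge10/3$. Then every
balanced sequence satisfies $\norm{F^i-F^i(0)}\to0$.
\end{prop}

\begin{proof}
If $\delta^2>(\theta-1)N$, this follows from Proposition \ref{pr-gap} and
\eqref{eq-bal} with $s=s_0$.

Assume then that $\delta^2\le(\theta-1)N$ and $p\ge10/3$. The first
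condition gives $\theta\ge3/2$ and $N\ge5/2$. The second gives
$\delta\ge2N/5\ge1$. Hence $\nu=k\theta$ with $1\le k\le r-1$, and
$N\le\frac{25}4(\theta-1)$. We go through the classification.
\begin{itemize}
\item If $r=2$, then $\delta=1$, so $N=5/2$ and $\theta=3/2$.
\item If $r\ge3$ and $\theta=2$, then $N=5$ and $\delta=3$. This
contradicts $\delta^2\le(\theta-1)N$.
\item If $r=3$ and $\theta=4$, then $N=9$ and $\delta=5$.
\end{itemize}
Two cases remain, and $k=1$ in both. We write $l$ for the signature
$(l,0,\dots,0)$.

Put $v^i=F^i-F^i(0)$, so that
\[
\norm{v^i}^2=\sum_{l\ge1}\norm{F^i_l}^2,\qquad
\norm{v^i}_2^2=\sum_{l\ge1}\omega_l\norm{F^i_l}^2 .
\]
Suppose that $\norm{v^i}^2\to\varepsilon>0$ along a subsequence, and pass
to that subsequence. In each case we shall find numbers $\eta_0$ and
$\kappa$ such that
\begin{equation}\label{eq-two}
\eta:=\frac{\varepsilon}{1-\varepsilon}\le\eta_0,\qquad
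\limsup_{i\to\infty}\frac{p^2}4\norm{v^i}_2^2\le\kappa\varepsilon .
\end{equation}
The formulas for $\varphi_s$ below come from Lemma \ref{le-singular}(2),
and the inequalities hold for all $l\ge1$.
\smallskip

\noindent\textit{The light cone in $\R^5$.} Here $r=2$,
$\nu=\theta=3/2$, $N=5/2$, $p=10/3$, $s_0=2/5$, and
$\omega_l=3/(2l+3)$. We have
\[
\varphi_s(l)=\frac{s^2}2-\frac1{10}+\frac1{2(2l+5)}-\frac{s^2}{2(2l+1)} .
\]
Thus $\varphi_{1/2}(l)\ge1/40$. For $s=1/2$ the right side of
\eqref{eq-bal} is $1/140$. Hence $\varepsilon\le2/7$, and we can take
$\eta_0=2/5$. Next,
\[
1+50\,\varphi_{s_0}(l)=\frac{25}{2l+5}-\frac4{2l+1}
=\Big(21-\frac{50}{2l+5}-\frac8{2l+1}\Big)\frac{\omega_l}3
\ge\frac{235}{63}\,\omega_l .
\]
So \eqref{eq-bal} with $s=s_0$ gives
$\limsup\norm{v^i}_2^2\le\frac{63}{235}\varepsilon$, and we can take
$\kappa=35/47$.
\smallskip

\noindent\textit{The rank one orbit of the exceptional cone.} Here $r=3$,
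$\nu=\theta=4$, $N=9$, $p=9/2$, and $s_0=5/9$. We have
\[
\varphi_s(l)=\frac{s^2}3-\frac19+\frac1{l+9}-\frac{s^2}{l+3} .
\]
Thus $\varphi_{3/5}(l)\ge2/225$. For $s=3/5$ the right side of
\eqref{eq-bal} is $2/1575$. Hence $\varepsilon\le1/7$, and we can take
$\eta_0=1/6$. Since $\omega_{l+1}/\omega_l=(l+4)/(l+9)$, the sequence
$(l+9)\omega_l$ decreases, and so it is at most $40/9$. Therefore
\[
\frac2{243}+\varphi_{s_0}(l)=\frac1{l+9}\Big(1-\frac{25(l+9)}{81(l+3)}\Big)
\ge\frac{37}{162(l+9)}\ge\frac{37}{720}\,\omega_l .
\]
This gives $\limsup\norm{v^i}_2^2\le\frac{160}{999}\varepsilon$, and we
can take $\kappa=30/37$.
\smallskip

Now apply Lemma \ref{le-HS} to $F^i$. We have
$|F^i(0)|^2\to1-\varepsilon$ and $\norm{v^i}_p\le C_p\norm{v^i}$. In the
limit, \eqref{eq-two} gives
\[
\big(C_p^p-(1-\varepsilon)^{p/2}\big)^\beta\le
\big(\kappa\varepsilon(1-\varepsilon)^{p/2-1}\big)^\beta
+\big(C_p^p\varepsilon^{p/2}\big)^\beta .
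\]
Divide by $\big(C_p^p(1-\varepsilon)^{p/2}\big)^\beta$ and use $C_p\ge1$.
The result is
\[
\big((1+\eta)^{p/2}-1\big)^\beta\le(\kappa\eta)^\beta+\eta^{p\beta/2}.
\]
Since $(1+\eta)^{p/2}-1\ge p\eta/2$ and $0<\eta\le\eta_0$, division by
$\eta^\beta$ yields
\[
(p/2)^\beta\le\kappa^\beta+\eta_0^{1/2}.
\]
This is false in both cases, because
\begin{align*}
(5/3)^{3/4}&>1.46>0.81+0.64>(35/47)^{3/4}+(2/5)^{1/2},\\
(9/4)^{2/5}&>1.38>0.93+0.41>(30/37)^{2/5}+(1/6)^{1/2}.\qedhere
\end{align*}
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{th-main}
Let $\nu$ be in the Wallach set, $0<\nu<n/r$, and $p=2n/(r\nu)$. Assume
that at least one of the following holds:
\[
\mathrm{(a)}\ d\le2,\qquad
\mathrm{(b)}\ \Big(\frac nr-\nu\Big)^2>\Big(\frac d2-1\Big)\frac nr,\qquad
\mathrm{(c)}\ p\ge\frac{10}3 .
\]
Then, for all $f\in L^2(\overline\Omega,d\mu_\nu)$,
\[
\int_V|\cE_\nu f(y)|^p\,dy\le
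\frac{(2\pi)^n}{\Gamma_\Omega(n/r)}\Big(\int|f|^2\,d\mu_\nu\Big)^{p/2}.
\]
Equality holds if and only if $f(x)=c\,e^{-(w,x)}$ with $c\in\C$ and
$w\in T(\Omega)$.
\end{thm}

\begin{proof}
Condition (a) implies (b), so Proposition \ref{pr-conv} applies in all
three cases. Take a balanced sequence $F^i$, which exists by Lemma
\ref{le-bal}. Then
\[
C_p=\lim_i\norm{F^i}_p\le
\lim_i\big(|F^i(0)|+C_p\norm{F^i-F^i(0)}\big)=1 .
\]
Thus $\norm F_p\le\norm F$ for all $F\in\cH_\nu$.

Equality holds for $J_w=U_w1$, since $U_w$ preserves both norms.
Conversely, suppose that $\norm F_p=\norm F=1$. By Lemma \ref{le-bal} and
Proposition \ref{pr-conv}, $U_wF$ is constant for some $w\in\cD$. As
$U_w$ is an involution, $F$ is a multiple of $J_w$. Proposition
\ref{pr-laplace} turns these statements into those of the theorem.
\end{proof}

\begin{thm}\label{th-wave}
For all $\phi\in\dot H^{1/2}(\R^4)$,
\[
\norm{e^{it|D|}\phi}_{L^{10/3}(\R^{1+4})}\le
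(54\pi)^{-1/10}\,\norm{\,|D|^{1/2}\phi}_{L^2(\R^4)}.
\]
Equality holds if and only if
$\widehat\phi(\xi)=c\,|\xi|^{-1}e^{-a|\xi|+b\cdot\xi}$ with $a,c\in\C$,
$b\in\C^4$ and $\re a>|\re b|$.
\end{thm}

\begin{proof}
Take $V=\R\times\R^4$ with $\Delta(t,x)=t^2-|x|^2$, and take $\nu=3/2$,
so that $p=10/3$. The measure $\mu_\nu$ is a multiple of the Lorentz
invariant measure $d\xi/|\xi|$ on $\{(|\xi|,\xi)\}$. Put
$f(|\xi|,\xi)=|\xi|\widehat\phi(\xi)$. Up to constant factors and a
linear change of variables, $\cE_\nu f$ is $e^{it|D|}\phi$, and the norm
of $f$ is $\norm{\,|D|^{1/2}\phi}_{L^2}$. So Theorem \ref{th-main}(c)
shows that the extremals are the stated functions.

It remains to evaluate both sides for one extremal. We choose
\[
e^{it|D|}\phi(x)=\big((1-it)^2+|x|^2\big)^{-3/2}.
\]
Differentiation at $t=0$ gives $|D|\phi=3(1+|x|^2)^{-5/2}$, so
\[
\norm{\,|D|^{1/2}\phi}_{L^2}^2=3\int_{\R^4}(1+|x|^2)^{-4}\,dx=\frac{\pi^2}2 .
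\]
The trace form on $V$ is twice the standard inner product, so
$dy=2^{5/2}\,dt\,dx$. Also $\Gamma_\Omega(5/2)=3\pi^2/\sqrt2$. Hence
\eqref{eq-int} gives
\[
\int_{\R^{1+4}}|e^{it|D|}\phi|^{10/3}\,dt\,dx=\frac{\pi^3}{12}.
\]
The tenth power of the sharp constant is therefore
$(\pi^3/12)^3(2/\pi^2)^5=(54\pi)^{-1}$.
\end{proof}

\begin{rem}
Let $\mathbb F=\R$ and $1\le k\le r$, or let $\mathbb F=\C$ and
$1\le k\le r-1$. Let $V$ be the space of Hermitian $r\times r$ matrices
over $\mathbb F$. A comparison of Laplace transforms shows that
$\xi\mapsto\xi\xi^*$ carries Lebesgue measure on $\mathbb F^{r\times k}$
to a multiple of $\mu_{k\theta}$. The integral
\[
\int_{\mathbb F^{r\times k}}e^{-i\tr(y\xi\xi^*)}\phi(\xi)\,d\xi,
\qquad y\in V,
\]
depends only on the orthogonal projection of $\phi$ onto the functions of
$\xi\xi^*$. By Theorem \ref{th-main}(a), the ratio of its $L^p(V)$ norm
to $\norm\phi_{L^2}$ is maximal exactly for the Gaussians
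$\phi(\xi)=c\,e^{-\tr(w\xi\xi^*)}$, with $c\ne0$ and $w\in T(\Omega)$.
Here $p=2(r+1)/k$ in the real case and $p=2r/k$ in the complex case.
Every rational exponent $p>2$ occurs.
\end{rem}

\begin{rem}\label{rem-open}
Theorem \ref{th-main} leaves the following cases open.
\begin{itemize}
\item The interval $N-1<\nu<N$, when $d\ge3$.
\item The light cones of dimension $n\ge6$.
\item The orbit of rank two of the exceptional cone.
\item The quaternionic orbits of rank $k$ with $(2r-2k-1)^2\le2r-1$.
\end{itemize}
We expect the same conclusion there, but a further idea is needed. For
the light cone in $\R^6$, Lemma \ref{le-singular}(2) shows that
\eqref{eq-test} with $q=p=3$ is satisfied by every unit vector, and so it
gives no information about extremals.
\end{rem}

\end{document}
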